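\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\E}{\mathbb E}\renewcommand{\P}{\mathbb P}
\newcommand{\Sq}{\mathcal S}\newcommand{\Lq}{\mathfrak L}\newcommand{\hh}{\mathfrak h}
\newcommand{\Q}{\mathcal Q}\newcommand{\cA}{\mathcal A}\newcommand{\A}{\mathsf A}
\newcommand{\cE}{\mathcal E}\newcommand{\F}{\mathcal F}\newcommand{\eps}{\varepsilon}
\newcommand{\ba}{\mathbf a}\newcommand{\be}{\mathbf e}\newcommand{\bp}{\mathbf p}
\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\Cov}{Cov}\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\tr}{tr}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}\newtheorem{lem}[theo]{Lemma}\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theo]{Definition}\newtheorem{remark}[theo]{Remark}

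\title{Gaussian free field fluctuations for alternating sign matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the height function of a uniformly random $n\times n$ alternating sign matrix, that is, of the six-vertex model with $a=b=c$ and Domain Wall Boundary Conditions. We prove that throughout the liquid region the centered height function converges, with no normalization, to an inhomogeneous Gaussian free field. Its covariance is the Dirichlet Green function of the second variation of the surface tension functional at the limit shape. The same holds for square ice with any boundary data for which the slope of the limit shape becomes extremal at the boundary of the liquid region.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and motivations}

A \emph{height function} on a subset of $\Z^2$ is an integer function $h$ with $h(x)\equiv x_1+x_2 \pmod 2$ whose values at neighboring sites differ by $\pm1$. Up to an additive constant, height functions are configurations of the six-vertex model. The uniform measure on them is the model with weights $a=b=c$, known as square ice. It has $\Delta=\frac12$, whereas determinantal methods apply at $\Delta=0$. Configurations with Domain Wall Boundary Conditions (DWBC) correspond to alternating sign matrices $(A_{kl})$ through
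\[
h(i,j)=i+j-2\sum_{k\le i,\ l\le j}A_{kl},\qquad 0\le i,j\le n .
\]

A large random alternating sign matrix has four frozen corners around a liquid region. Aggarwal \cite{Agg} proved the formula of Colomo and Pronko \cite{CP} for the curve between them, and Bufetov and Obukhov \cite{BO} found the limit shape. The fluctuations on the boundary of the liquid region are also understood. At the four tangency points they are given by the GUE-corners process \cite{Gor,GP}, which Gorin and Liechty \cite{GL} extended to all $\Delta<1$. Elsewhere on the curve one sees Tracy--Widom laws and the Airy line ensemble \cite{ACJ,Li,Liao,LZ}.

This leaves the liquid region itself. There one expects a Gaussian free field; see the discussion of the rough phase in \cite[Section 1.1]{GL}. For dimers this is the prediction of Kenyon and Okounkov \cite{KO}, and it is a theorem for many domains, including the Aztec diamond, which is DWBC at $\Delta=0$; see \cite{Ken,Pet,CJY,BG}. For $\Delta\ne0$, Granet, Budzynski, Dubail and Jacobsen \cite{GBDJ} predicted an \emph{inhomogeneous} field, whose stiffness varies from point to point.

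Away from free fermions, convergence to the Gaussian free field has been proved for weakly interacting dimers in the plane \cite{GMT}, for the six-vertex model in the plane at zero slope \cite{DKLM,OAI}, and, in ranges of $\Delta$, for domains with piecewise constant boundary values \cite{ADHLM}. In all these settings the limit shape is a plane. We treat a curved limit shape with a frozen boundary, and in particular we prove that the fluctuations of alternating sign matrices are given by an inhomogeneous Gaussian free field.

\subsection{Main results}

Let $\Omega\subset\R^2$ be a bounded Lipschitz domain. Let $b_n$ be height functions on $\Z^2$ such that $\frac1n b_n(n\,\cdot)$ converges locally uniformly, and let $\P_n$ be the uniform measure on height functions equal to $b_n$ outside $n\Omega$. Alternating sign matrices correspond to $\Omega=(0,1)^2$ and $b_n(i,j)=|i-j|$.

Slopes of height functions lie in the closure of $\Sq=(-1,1)^2$. The \emph{surface tension} $\sigma(s)$ is minus the entropy per site at slope $s$. The function $\frac1nh(n\,\cdot)$ converges to the \emph{limit shape} $\hh$, which minimizes $\int_\Omega\sigma(\nabla\hh)$. The \emph{liquid region} $\Lq$ is the largest open subset of $\Omega$ on which $\hh$ is $C^1$ with $\nabla \hh\in\Sq$. We show in Proposition \ref{P_sigma} that the Hessian $\sigma''$ is continuous and positive definite on $\Sq$.

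\begin{definition}
For $f\in C_c^\infty(\Lq)$ set $X_f=n^{-2}\sum_x f(x/n)h(x)$ and
\[
\mathsf G(f)=\sup_{u\in C_c^\infty(\Lq)}\Bigl\{2\int fu-\int\nabla u\cdot\sigma''(\nabla\hh)\nabla u\Bigr\}.
\]
Thus $\mathsf G$ is the quadratic form of the Dirichlet Green function of $-\dv(\sigma''(\nabla\hh)\nabla)$ in $\Lq$.
\end{definition}

\begin{theo}\label{T_ASM}
Let $h$ be the height function of a uniformly random $n\times n$ alternating sign matrix. For every $f\in C_c^\infty(\Lq)$ we have $\mathsf G(f)<\infty$ and
\begin{equation}\label{eq_main}
\lim_{n\to\infty}\bigl(X_f-\E X_f\bigr)=\mathcal N\bigl(0,\mathsf G(f)\bigr),
\end{equation}
in distribution and in the sense of moments.
\end{theo}

By linearity the convergence is joint over finitely many $f$. So $h-\E h$ converges to the centered Gaussian field with formal density $\exp\bigl(-\frac12\int\nabla u\cdot\sigma''(\nabla\hh)\nabla u\bigr)$ and zero boundary values. Theorem \ref{T_ASM} is a case of the following universality statement.

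\begin{theo}\label{T_general}
Suppose that $\nabla\hh(z)$ approaches $\partial\Sq$ whenever $z\in\Lq$ approaches $\partial\Lq$. Then the conclusion of Theorem \ref{T_ASM} holds for $\P_n$.
\end{theo}

\subsection{Further directions}

Our argument uses the weights $a=b=c$ through the identities of Section \ref{S_towers}, and it does not cover other weights. We expect Theorem \ref{T_ASM} for all $|\Delta|<1$, and an additional discrete component for $\Delta<-1$. We also do not treat test functions whose support meets the arctic curve.

\subsection{An outline of the proofs}

We use neither the Izergin--Korepin determinant nor the Bethe ansatz. Luby, Randall and Sinclair \cite{LRS} found a Markov chain on ice configurations, built from \emph{tower moves}, under which the expected volume between two surfaces does not grow. In Section \ref{S_towers} we turn this into an exact identity: covariances of heights are Green functions of a reversible random walk on the set of moves, with explicit local conductances. This is an analogue of the Helffer--Sj\"ostrand representation \cite{HS}, which Naddaf and Spencer \cite{NS} combined with homogenization for continuous convex gradient models. Discrete Bochner identities of a related kind appear in \cite{For,BCDP}.

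Our walk is degenerate wherever the surface is locally frozen. In Section \ref{S_invariant} we homogenize it and express the homogenized matrix through $\sigma''$. In Section \ref{S_regularity} we show that frozen patches in the liquid region have superexponential tails, by an improvement of flatness in the style of \cite{Sav,AS}.

Section \ref{S_proofs} deals with the arctic boundary, near which we have no local estimates. Four explicit divergence-free flows produce barriers for the walk, and these force the Dirichlet condition. This works once the heights in a small square have been revealed. We then show that a small square carries almost no information about the macroscopic field.

\section{Tower moves and a random walk representation}\label{S_towers}

\subsection{Known facts}

A measure is \emph{Gibbs} if it is uniform on each finite set given the heights outside. We interpolate height functions bilinearly. If $\nabla\varphi\in\Sq$, we write $\lfloor\varphi\rfloor$ for the largest height function below $\varphi$. We use the following results.

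\begin{itemize}
\item[(F1)] Uniform measures are stochastically increasing in their boundary values. Hence revealing a height next to an already known one moves the conditional law by at most $2$ in the sup norm. By Azuma's inequality, $h(x)-h(y)$ is sub-Gaussian with variance $C|x-y|$. See \cite{CEP,She}; the same argument applies on tori and cylinders.
\item[(F2)] The function $\sigma$ is continuous and convex on $\overline\Sq$ and strictly convex on $\Sq$. For $s\in\Sq$ there is a unique ergodic gradient Gibbs measure $\mu_s$ of slope $s$, and its entropy per site is $-\sigma(s)$. The number of height functions near a profile $u$ at scale $n$ is $\exp(-n^2\int\sigma(\nabla u)+o(n^2))$. See \cite[Chapters 6--9]{She} and \cite{LT}.
\item[(F3)] For finite $A,B\subset\Z^m$, let $M_-$ and $M_+$ be the sets of midpoints $\frac{a+b}2$ rounded down and up in each coordinate. Then $|A||B|\le|M_-||M_+|$ \cite{KL}. Apply this to $(h-\text{parity})/2$. For sets $A,B$ of height functions, at least $\sqrt{|A||B|}$ height functions lie within $1$ of a midpoint.
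\item[(F4)] Let $\sigma$ be bounded and convex on $\overline\Sq$, and $C^2$ with $\sigma''>0$ in $\Sq$. Then minimizers $u$ of $\int\sigma(\nabla u)$ in planar domains are unique, and $\nabla u$ is continuous as a map to $\overline\Sq$ with $\partial\Sq$ collapsed to a point \cite[Section 4]{DS}.
\item[(F5)] Let $u$ be continuous on $\R^2$ with $u(x)=o(|x|)$, and suppose no plane cuts a bounded cap off its graph. Then the graph is a cylinder. This is Bernstein's theorem in the form of \cite{AV}.
\end{itemize}

\begin{lem}\label{L_tails}
Let $X=\sum a_xh(x)$ with $\sum|a_x|\le1$, under any boundary conditions. If $X$ lies in an interval of length $w\ge1$ with probability at least $0.9$, then $\P(|X-\E X|>tw)\le Ce^{-ct}$ with absolute constants.
\end{lem}
\begin{proof}
Take the interval to be $[0,w]$ and put $q(t)=\P(X>t)$. By (F3), $0.9\,q(2t+2)\le q(t)^2$. Iterate from $q(w)\le0.1$, and treat the lower tail in the same way.
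\end{proof}

\subsection{Towers and flows}

Fix the heights on a set of \emph{pinned} sites with finite complement, and take the uniform measure on extensions. Sites at which all extensions agree are also called pinned. If the pinned data are random, the operators below act for each value of the data, and $\E$ includes the average over it.

Suppose a site $x$ has at most one lower neighbor. If it has one, say $x-d$, then the only possible lower neighbor of $x-d$ is $x-2d$, and so on. We get a straight segment from $x$ which, if finite, ends at a local minimum. This is the \emph{tower} with \emph{top} $x$, and the local minimum is its \emph{base}. Raising the tower by $2$ gives a height function. The inverse operation is the symmetric lowering operation started at the base.

A tower is \emph{blocked} if it contains a pinned site. A \emph{move} $e$ is a configuration $h$ together with an unblocked tower that can be raised, and $h+e$ is the result. Let $\ell_e$ be the length of the tower, $x_e$ its base, and $d_e$ its uphill unit direction. For \emph{singletons}, that is $\ell_e=1$, put $d_e=0$ and $r_e=2$. Otherwise put $r_e=1$. Set $c_e=r_e/\ell_e$.

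For functions $U$ of configurations and $g,g'$ of moves, define
\[
DU(e)=\frac{U(h+e)-U(h)}{\ell_e},\qquad \langle g,g'\rangle=\E\sum_{e\text{ from }h}r_e\ell_e\,g(e)g'(e).
\]
The adjoint of $D$ is
\[
D^*g(h)=\sum_{e\text{ into }h}r_eg(e)-\sum_{e\text{ from }h}r_eg(e).
\]
The operator $-D^*D$ generates the chain that performs each move and its inverse at rate $c_e$. For the volume $N=\frac12\sum_x h(x)$, summed over unpinned sites, we have $DN=1$.

\begin{lem}\label{L_flows}
For $\alpha\in\{0,\pm\be_1,\pm\be_2\}$ let $\omega^\alpha(e)=1+\alpha\cdot d_e$. Then $DD^*\omega^\alpha\ge0$. Moreover, $DD^*1\ge1$ on singletons adjacent to a pinned site.
\end{lem}
\begin{proof}
Attach each raising operation to its top and each lowering operation to its base, including the blocked ones. Give them weights $r\omega^\alpha$ and $-r\omega^\alpha$. Let $\partial_i^2$ be the second difference in direction $i$. For $\alpha=0$ the weight at $x$ is $\frac12(\partial_1^2+\partial_2^2)h(x)$. For $\alpha=\be_1$ we add $\frac14(h(x+\be_1)-h(x-\be_1))\,\partial_2^2h(x)$, and the other $\alpha$ are symmetric. By summation by parts, the total weight in a large box does not depend on the unpinned heights. Hence
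\[
D^*\omega^\alpha=\text{const}+\sum_{\text{blocked raisings}}r\omega^\alpha-\sum_{\text{blocked lowerings}}r\omega^\alpha .
\]
A blocked raising at $x$ remains a blocked raising when unpinned heights increase. Its weight stays the same or becomes the maximal value $2$. Lowerings are symmetric. So the term of each site is increasing in $h$. For $\alpha=0$, the term of a pinned site is half its Laplacian, which grows by $1$ when a neighbor is raised.
\end{proof}

\subsection{A Bochner identity}

We now make the set of moves into an electrical network with conductances $\kappa$. For functions on its oriented edges write $(\xi,\xi')=\frac12\E\sum_{e\text{ from }h}\sum_{e'}\kappa(e,e')\,\xi\xi'$, and put $\nabla g(e,e')=g(e')-g(e)$.

\begin{prop}\label{P_Bochner}
There are conductances $\kappa\ge0$ such that the symmetric operator $\cA$ with quadratic form
\[
\Q(g)=\langle g,\cA g\rangle=(\nabla g,\nabla g)+\langle g,\,g\,DD^*1\rangle
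\]
satisfies $\cA D=DD^*D$ and $\E(D^*g)^2\le\Q(g)$ for all $g$. The edges are of two kinds.
\begin{enumerate}
\item If $e,\tau$ are disjoint moves from $h$, a \emph{passive} edge joins $(h,e)$ to $(h+\tau,e)$. Its conductance is $r_e\ell_ec_\tau$.
\item For a \emph{contact} edge, the two moves and the difference of their configurations lie in a connected union of two towers. The conductance is determined locally and is at most polynomial in the size of this union.
\end{enumerate}
If a tower of length $\ell\ge2$ is raised one site at a time, then it is joined to the first and to the last of these singletons by contact edges of conductance at least $1/\ell$.
\end{prop}
\begin{proof}
Identify $h$ with the set of \emph{cubes} $(x,k)$ with $k\equiv x_1+x_2+1$ and $k<h(x)$. This set is an ideal for the order generated by $(y,k-1)<(x,k)$, $y\sim x$. A move adds a chain of cubes.

Put $u_e=\ell_eg(e)$. In $\sum_h(D^*g)^2$, the coefficient of $2u_eu_{e'}$ is $+c_ec_{e'}$ if the two moves have the same initial or the same final configuration. It is $-c_ec_{e'}$ if they are consecutive. We add terms $t\,(\oint u)^2$ for the following cycles in the space of configurations.
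\begin{itemize}
\item \emph{Squares}, formed by disjoint moves $e,\tau$ from one configuration, with $t=c_ec_\tau$.
\item \emph{Triangles}, formed by a move and its splitting into consecutive moves $e,\tau$, with $t=c_ec_\tau$.
\item \emph{Quadrilaterals}, formed by moves $e,\tau$ of length at least $2$ from one configuration that share only their lowest cube, and completed by $\tau\setminus e$ and $e\setminus\tau$, with $t=c_ec_\tau$.
\item The analogous quadrilaterals for two moves into one configuration that share only their highest cube.
\end{itemize}
Two moves from one configuration are disjoint, or nested, or share only the lowest cube. The same holds, with the highest cube, for two moves into one configuration. Since $c$ decreases with length, each positive off-diagonal coefficient is made nonpositive by its cycle.

A cycle contributes positive off-diagonal terms only to consecutive pairs $(e,\tau)$, and contributes at most $c_ec_\tau$. Such a pair lies in at most one cycle. Indeed, the pair and the type determine the cycle, and the four types have different order relations between the cubes of $e$ and $\tau$:
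\begin{itemize}
\item in a square there are none;
\item in a triangle all of $e$ is below all of $\tau$;
\item in the third type $\ell_e\ge2$ and only the lowest cube of $e$ is below $\tau$;
\item in the fourth type $\ell_\tau\ge2$ and only the highest cube of $\tau$ is above $e$.
\end{itemize}
So the resulting form $\Q$ has nonpositive off-diagonal coefficients, and we define $\kappa$ as their negatives in the variables $g$.

The circulations vanish for $g=DU$, which gives $\cA D=DD^*D$. In particular the row sums are $\cA1=\cA DN=DD^*1$. Opposite sides of squares give the passive edges, and all remaining pairs are contact edges. The triangles give the last claim, with $\kappa\ge2\ell(\frac1{\ell-1}-\frac1\ell)$.
\end{proof}

The proof uses only the order on cubes. It therefore applies on wide cylinders whose slope around the cylinder is not extremal.

\subsection{Paths in the network}

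A \emph{run} is a horizontal or vertical segment along which $h$ is monotone. Let $\rho_x$ be one plus the length of the longest run containing $x$ or a neighbor of $x$. In a bounded planar domain we truncate $\rho_x$ at twice the diameter.

\begin{lem}\label{L_paths}
To each $h$ and unpinned $x$ one can assign a singleton $\iota(x,h)$ at $x$, equal to $(h,x)$ when $x$ is a local minimum, with the following property. Put $\tilde g(x)=g(\iota(x,h))$, and $\tilde g=0$ at pinned sites. Then, for an absolute constant $C_0$,
\begin{equation}\label{eq_paths}
\E\sum_xe^{-C_0\rho_x}\Bigl(\sum_{y\sim x}|\tilde g(y)-\tilde g(x)|^2+\sum_{e\ni x}|g(e)-\tilde g(x)|^2\Bigr)\le\Q(g).
\end{equation}
\end{lem}
\begin{proof}
Let $h^{\max}$ be the highest extension, and let $q_x$ be the lowest cube over $x$ outside $h\wedge(h^{\max}-2)$. It touches the surface $h$. Add to $h$ all cubes below $q_x$, and remove $q_x$ and all cubes above it. Let $\iota(x,h)$ be the move that adds $q_x$ to the result. The changes take place in the cone $\{z:|h(z)-h(x)|=|z-x|_1\}$. This cone is a union of four Young diagrams of diameter $O(\rho_x)$.

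For unpinned neighbors $x,y$, one of the two cubes covers the other, say $q_x<q_y$. Starting from $\iota(x,h)$, add the other missing cubes below $q_y$ one at a time, along passive edges. Then $\{q_x,q_y\}$ is a tower. Pass through it to its last singleton, and continue along passive edges to $\iota(y,h)$. This path has length $O(\rho_x^2)$. Given $\rho_x$, one recovers $h$ from any edge of the path together with the shapes of the changed regions and the step number. That leaves $e^{O(\rho_x)}$ possibilities, and Cauchy--Schwarz gives the bound.

If a neighbor is pinned, use the last claim of Lemma \ref{L_flows} instead. Finally, $e\ni x$ is joined to $\iota(x,h)$ through its first singleton and its subtower with top $x$.
\end{proof}

\begin{cor}\label{C_HS}
The operator $\cA$ is invertible and $\cA^{-1}$ preserves positivity. For a function $G$, its \emph{kernel} $g=\cA^{-1}DG$ satisfies
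\[
\langle g,DF\rangle=\Cov(G,F),\qquad\Q(g)=\Var G,\qquad\|g\|_\infty\le C(\max N-\min N)^2\|G\|_\infty .
\]
For random pinned data, the covariance and variance here are conditional ones, averaged over the data.
\end{cor}
\begin{proof}
By \eqref{eq_paths}, $\cA$ is positive definite. Its off-diagonal entries are nonpositive, so $\cA^{-1}\ge0$. If $D^*DU=G-\E G$, then $g=DU$, which gives the two identities.

For small $\eps$ the Markov kernel $I-\eps D^*D$ preserves increasing functions, because $I-\eps\cA\ge0$. By Strassen's theorem it has an order-preserving coupling $h\le h'$. By Lemma \ref{L_flows}, $N(h')-N(h)$ is a supermartingale. When $h\ne h'$, some singleton from $h$ adds a cube of $h'$. We may let $h$ make this jump separately from the jumps of $h'$, which preserves the order. The supermartingale then moves at rate at least $2$ until it vanishes. So the expected coupling time is $O((\max N-\min N)^2)$, and this bounds the oscillation of $U$.
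\end{proof}

\section{Homogenization}\label{S_invariant}

\subsection{Cylinder measures}

Let $\ba\in\{(1,0),(0,1),(1,1)\}$ and let $L$ be large and even. Consider height functions such that $h-s_0\cdot x$ has period $L\ba^\perp$, where $s_0\perp\ba$. Let $H_t$ be the sum of $h-s_0\cdot x$ over the $L$ sites of the level $\ba\cdot x=t$. The transfer matrix between consecutive levels with weight $e^{\beta(H_{t+1}-H_t)}$ has Perron eigenvalue $e^{LF_L(\beta)}$. It defines a stationary Markov chain, which is a translation-invariant gradient Gibbs measure on the cylinder of slope $s=s_0+F_L'(\beta)\ba$.

We keep $s$ in a compact subset of $\Sq$. By (F1) and (F2), these measures converge locally to $\mu_s$ as $L\to\infty$, and the Legendre transform of $F_L$ converges to $\lambda\mapsto\sigma(s_0+\lambda\ba)$. For the same reason $\mu_s$ is continuous in $s$.

\begin{lem}\label{L_cyl}
For each $p$, $\E e^{p\rho_0}$ is bounded over cylinder measures with $L\ge L_0(p)$, and hence over the measures $\mu_s$. The bound is locally uniform in $s$.
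\end{lem}
\begin{proof}
Let $E_R$ be the event that a given segment of length $R$ is a run. By (F2), forcing a run of length $L$ multiplies the partition function of a slab of $L$ levels with free ends by at most $e^{-cL^2}$. Ratios of entries of the Perron vectors are at most $e^{CL^2}$. Thus $\P(E_R)\le e^{CL^2-cRL}$, which suffices for $R\ge C'L$.

Suppose now that $\P(E_R)\ge e^{-pR}$ along a sequence with $R\to\infty$ and $R\le C'L$. Condition on $E_R$ and rescale by $R$. By (F1) and (F2) we obtain a Lipschitz limit $u$ with three properties:
\begin{itemize}
\item it has an extremal segment;
\item $u(x)-s\cdot x=O(1+|x|^{2/3})$;
\item it minimizes $\int\sigma(\nabla u)$ under compact perturbations, in the plane or on a cylinder.
\end{itemize}
If a plane cut off a cap, a generic nearby plane would touch the graph at an isolated point. Cutting off a small cap there would lower the integral, by strict convexity. So (F5) shows that $u(x)-s\cdot x$ depends on one linear coordinate. If it were not constant, replacing it by a chord along a long strip would lower the integral. Hence $u$ is affine with slope $s\in\Sq$, and has no extremal segment. This is a contradiction.
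\end{proof}

\subsection{The homogenized matrix}

Fix $\mu=\mu_s$. In this subsection all functions on moves and edges are translation covariant, and $\langle\cdot,\cdot\rangle$ and $(\cdot,\cdot)$ are taken per site. Let $\mathcal H$ be the Hilbert space of antisymmetric edge functions. A function of moves is \emph{local} if it vanishes on long moves and depends on finitely many height differences near $x_e$. An element of $\mathcal H$ is \emph{closed} if its sum around every cycle of the network vanishes. The gradients $\nabla x_i$ of the coordinates of $x_e$ are closed.

Let $\mathsf t_i(\xi)$ be the expected sum of $\xi$ along the path from $\iota(0,h)$ to $\iota(\be_i,h)$. By Lemmas \ref{L_paths} and \ref{L_cyl} it is a bounded functional, and we identify it with an element of $\mathcal H$. We have $\mathsf t_i(\nabla x_j)=\delta_{ij}$, and $\mathsf t_i(\nabla\chi)=0$ for local $\chi$. Therefore the matrix $\A(s)$ defined by
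\[
\bp\cdot\A(s)\bp=\inf_{\chi\text{ local}}\|\nabla(\bp\cdot x+\chi)\|^2_{\mathcal H}
\]
is positive definite.

\begin{lem}\label{L_closed}
A closed $\xi\in\mathcal H$ with $\mathsf t_1(\xi)=\mathsf t_2(\xi)=0$ is a limit of gradients of local functions.
\end{lem}
\begin{proof}
{\bf Step 1.} We show that $\xi$ is a weak limit of gradients of bounded measurable functions.

Write $\xi=\nabla\Xi$ on each component of the network. Differences of $\Xi$ are covariant. The increments of $y\mapsto\Xi(\iota(y,h))$ are stationary and integrable with mean zero. By the ergodic theorem this function grows sublinearly in $L^1$.

Let $w$ be a smooth probability density on the unit disc, and let $\hat w\in C_c^\infty$ be nonnegative and equal to $1$ on the disc of radius $10$. For a large fixed $p$, the averages $Z_R(x)=R^{-2}\sum_y\hat w(\frac{y-x}R)\rho_y^p$ converge to a constant. Let $\eta$ be a Lipschitz function of compact support that equals $1$ near this constant. Let $m_0$ be the density of local minima, and let $T_R$ be truncation to $[-R,R]$. Define
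\[
u_R(h,e)=\frac{\eta(Z_R(x_e))}{m_0R^2}\sum_{y\text{ local minimum}}w\Bigl(\frac{y-x_e}R\Bigr)\,T_R\bigl(\Xi(h,e)-\Xi(h,y)\bigr).
\]
Consider an edge at whose initial vertex $\eta\ne0$. Its two configurations differ by at most two moves $\tau$. Let $\xi(y;\tau)$ be the value of $\xi$ on the passive edge that performs $\tau$ and keeps the singleton $y$. Then
\begin{equation}\label{eq_uR}
|\nabla u_R|\le C|\xi|+\frac C{R^2}\sum_\tau\sum_{|y-x_e|\le R}|\xi(y;\tau)|+\Theta .
\end{equation}
Here $\Theta$ accounts for the changes of $w$, of $\eta$ and of the set of local minima.

On a contact edge, $\Theta$ is polynomial in the nearby run lengths. On a passive edge, it is $1/R$ times a polynomial in the run lengths near $\tau$, and it vanishes unless these runs come within $CR$ of $x_e$. So $\|\Theta\|_{\mathcal H}\le C$.

For the middle term, fix $\tau$ and $y$. The edges that perform $\tau$ and have $\eta\ne0$ and $|x_e-y|\le R$ have total conductance at most $CR^2c_\tau$. For passive edges this follows from $Z_R\le C$. Contact edges with $Z_R\le C$ have size $O(R^{2/p})$, which is enough for large $p$. By Cauchy--Schwarz and translation invariance, the middle term has norm at most $C\|\xi\|$.

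Thus $\nabla u_R$ is bounded in $\mathcal H$. On each fixed edge it converges in probability to $\xi$. Indeed, the argument of $T_R$ is $o(R)$ for most $y$, the cutoff equals $1$ with probability tending to one, and $\sum_y\xi(y;\tau)^2<\infty$. Weak convergence follows.

{\bf Step 2.} We show that local functions are dense among measurable functions for the norm $\langle u,u\rangle+\|\nabla u\|^2$. It suffices to find, for each local $\phi$, functions $u_m$ in the closure of local functions such that $(1+\cA)u_m\to\phi$ in $L^2$. Any $u$ orthogonal to local functions then has $\langle u,\phi\rangle=0$ for all local $\phi$.

Let $\cA_m$ retain the edges that involve only towers of length at most $m$. It generates a particle system with one marked particle, with range $O(m)$ and rates polynomial in $m$. Put $u_m=\int_0^me^{-t(1+\cA_m)}\phi\,dt$, so that $|u_m|\le\|\phi\|_\infty$. The usual count of chains of updates in the graphical construction shows that the oscillations of $u_m$ in the sites farther than $m^C$ from $x_e$ sum to at most $e^{-m}$. A tower longer than $m$ occurs within distance $m^C$ of $x_e$ with probability $O(e^{-m})$. Hence $(\cA-\cA_m)u_m\to0$ in $L^2$, while $(1+\cA_m)u_m\to\phi$.
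\end{proof}

Let $\xi_i$ be the projection of $\nabla x_i$ orthogonally to local gradients. Lemma \ref{L_closed} gives $(\xi_i,\xi)=\sum_j\A_{ij}\mathsf t_j(\xi)$ for every closed $\xi$. The orthogonal complement of the closed elements is spanned by \emph{local cycles}, meaning the functionals $\xi\mapsto\E[\mathbf 1_{\text{pattern}}\oint\xi]$ for a cycle contained in a finite pattern. So for every $\eps>0$ there are local functions $\chi_i$ and finite combinations $\mathsf c_i$ of local cycles with
\begin{equation}\label{eq_FD}
\Bigl\|\nabla(x_i+\chi_i)-\sum_j\A_{ij}(s)\,\mathsf t_j-\mathsf c_i\Bigr\|<\eps,\qquad\bigl|(\nabla(x_i+\chi_i),\nabla(x_j+\chi_j))-\A_{ij}(s)\bigr|<\eps .
\end{equation}
The edge functions representing $\mathsf t_j$ and $\mathsf c_i$ are the same for all Gibbs measures. The paths with $\rho_0>K$ contribute at most $\E[e^{C_0\rho_0};\rho_0>K]^{1/2}$ to the norm of $\mathsf t_j$. Therefore \eqref{eq_FD} persists for Gibbs measures that are locally close to $\mu_s$ and have $\E e^{4C_0\rho_0}$ bounded. Pairing \eqref{eq_FD} under $\mu_{s'}$ with the projections $\xi_k$ for $s'$ shows that $\A$ is continuous.

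\subsection{Slowly varying measures}

Define the speeds of the flows of Lemma \ref{L_flows},
\[
v^\alpha(s)=2\,\E_{\mu_s}\sum_{e\ni0}r_e\omega^\alpha(e),\qquad v=v^0>0 .
\]
They are continuous in $s$.

We consider sequences of Gibbs measures of two types. In the plane, the macroscopic coordinate is $z=x/n$ and we put $V=n^2$. On cylinders with $L\to\infty$, it is $z=\ba\cdot x/n$ and we put $V=nL$; vectors in the $z$ direction are then multiples of $\ba$. Write $X_f=V^{-1}\sum_xf(z)h(x)$.

The sequence is \emph{regular} on an open set $O$, with continuous slope $s(z)\in\Sq$, if two conditions hold. First, $\E e^{4C_0\rho_x}$ is bounded on compact subsets of $O$. Second, the law seen from $x$, averaged over a macroscopic box, converges locally to the average of $\mu_{s(z)}$ over that box. We form the network after revealing and pinning the heights in a set $P$. This set is a finite union of squares whose macroscopic positions and sizes converge, or the complement of a slab.

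\begin{prop}\label{P_hom}
In a regular sequence, suppose that $\frac{n^2}V\Q(g_n)$ is bounded and that $P$ has interior in each component of $O$. Then $\tilde g_n$ is bounded in $L^{3/2}(\P\otimes dz)$ on compact sets. Along a subsequence, $\E\tilde g_n$ (averaged over levels on cylinders) converges in $L^2_{loc}$ to some $\gamma\in H^1_{loc}(O)$ that vanishes on $P$. With $\A=\A(s(z))$ and $v=v(s(z))$:
\begin{enumerate}
\item $\int_O\nabla\gamma\cdot\A\nabla\gamma\le\liminf\frac{n^2}V\Q(g_n)$.
\item For $\varphi\in C_c^\infty(O\setminus P)$ there are functions $\varphi_n$ on moves, converging uniformly to $\varphi(z(x_e))$, with $\frac{n^2}V\Q(g_n,\varphi_n)\to\int\nabla\varphi\cdot\A\nabla\gamma$.
\item $\langle g_n,DX_f\rangle\to\int fv\gamma$ for continuous $f$ of compact support in $O$.
\end{enumerate}
\end{prop}
\begin{proof}
By \eqref{eq_paths} and H\"older's inequality, the macroscopic gradient of $\tilde g_n$ is locally bounded in $L^{3/2}(\P\otimes dz)$, and that of $\E\tilde g_n$ is locally bounded in $L^2$. Poincar\'e's inequality and Rellich's theorem give the first claims.

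Let $\bp$ be a smooth vector field with compact support in $O\setminus P$. Take a partition of unity $\zeta_k$ so fine that one choice $\chi_i^k,\mathsf c_i^k$ in \eqref{eq_FD} works for all slopes on the support of $\zeta_k$. Put
\[
\xi=\frac1n\sum_{k,i}\zeta_kp_i\,\nabla(x_i+\chi_i^k).
\]
By \eqref{eq_FD} and convexity, $\limsup\frac{n^2}V(\xi,\xi)\le\int\bp\cdot\A\bp+C\eps$. Now substitute the first part of \eqref{eq_FD} into $(\xi,\nabla g_n)$. The coefficient $\zeta_kp_i$ can be frozen along each path and each cycle, with an error $O(1/n)$. The cycles then contribute zero, and the paths contribute increments of $\E\tilde g_n$. Hence
\[
\limsup\Bigl|\frac{n^2}V(\xi,\nabla g_n)-\int\bp\cdot\A\nabla\gamma\Bigr|\le C\eps .
\]
Cauchy--Schwarz and a supremum over $\bp$ give claim 1.

For claim 2 take $\bp=\nabla\varphi$ and $\varphi_n=\varphi+\frac1n\sum\zeta_kp_i\chi_i^k$. Then $\frac{n^2}V\|\nabla\varphi_n-\xi\|^2\to0$. The term with $DD^*1$ is negligible, since on the support of $\varphi$ it requires a macroscopic run. Let $\eps\to0$ slowly.

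For claim 3, write $\langle g_n,DX_f\rangle=\frac2V\E\sum_xf\sum_{e\ni x}r_eg_n(e)$. By \eqref{eq_paths} we may replace $g_n(e)$ by the average of $\tilde g_n$ over a block of fixed size $K$. The block average of $2\sum_{e\ni x}r_e$ tends to $v$ in $L^3$, as $n\to\infty$ and then $K\to\infty$, by ergodicity of $\mu_s$. H\"older's inequality finishes the proof.
\end{proof}

\subsection{Relation to the surface tension}

\begin{prop}\label{P_sigma}
We have $\sigma\in C^2(\Sq)$ and $\sigma''=\A/v^2$. Moreover,
\begin{equation}\label{eq_v}
\dv\bigl(\sigma''(\nabla\hh)\,\nabla[v(\nabla\hh)]\bigr)=0\quad\text{weakly in }\Lq .
\end{equation}
\end{prop}
Harmonicity of growth speeds in the sense of \eqref{eq_v} was identified as a general feature of anisotropic growth by Borodin and Toninelli \cite{BT}.
\begin{proof}
Take a cylinder measure and pin everything outside the slab $0<\ba\cdot x<n$. Let $G=V^{-1}\sum_{0<t<n}H_t$. For fixed $L$, the increments of $H_t$ are an additive functional of a finite Markov chain, with variance $LF_L''$ per step. By the local limit theorem, $H$ conditioned on the ends is asymptotically a Brownian bridge. So the averaged conditional variance of $G$ is asymptotic to $\frac{n^2}V\frac{F_L''}{12}$.

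Let $n$ grow fast enough with $L$, and put $g=\frac V{n^2}\cA^{-1}DG$. Then
\[
\frac{n^2}V\Q(g)=\langle g,DG\rangle=\frac{F_L''}{12}+o(1).
\]
By \eqref{eq_paths}, the middle term is at most a constant times the square root of the first. So all three are bounded. Proposition \ref{P_hom} gives a limit $\gamma$ with $-(\ba\cdot\A\ba)\gamma''=v$ and $\gamma(0)=\gamma(1)=0$, and it gives $F_L''/12\to v\int\gamma$. Thus $1/F_L''\to\ba\cdot\A\ba/v^2$ along every sequence with converging slopes. Since $1/F_L''$ is the second derivative of the Legendre transform of $F_L$, we get $\partial_\ba^2\sigma=\ba\cdot\A\ba/v^2$. The three directions $\ba$ determine the Hessian.

Next, evaluate a function $\varphi$ of sites at the top of each move. As in Lemma \ref{L_flows}, $D^*\varphi=\sum_x\nabla\varphi(x)\cdot J(x)$, where
\[
J_i(x)=\tfrac12\bigl(h(x+\be_i)-h(x)\bigr)+\sum_{e\text{ into }h,\ e\ni x,\,x+\be_i}d_e\cdot\be_i .
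\]
On a fixed cylinder, take $\varphi=\varphi(\ba\cdot x)$ slowly varying and compactly supported. The covariance of $D^*\varphi$ with $\sum_t\varphi'(t)(H_{t+1}-H_t)$ is asymptotic to $L\int\varphi'^2$ times $\partial_\beta\E[\ba\cdot J]$. By adjointness it is also asymptotic to $L\int\varphi'^2$ times $2\E\sum_{e\ni0}r_e$. Letting $L\to\infty$, we find that $\bar J(s)=\E_{\mu_s}J$ satisfies $\partial_\ba(\ba\cdot\bar J)=v\,\partial_\ba^2\sigma$.

So $v\sigma''$ is the symmetrized gradient of $\bar J$. If $\mathsf C$ is the adjugate of $\sigma''$, this implies $\sum\partial_i\partial_j(v\mathsf C_{ij})=0$ in distributions.

On a small disc, let $\hat v\in W^{2,4}_{loc}$ solve $\sum\mathsf C_{ij}\partial_i\partial_j\hat v=0$ with the boundary values of $v$ \cite[Chapter 9]{GT}. Since $\mathsf C$ is divergence free, $\int(v-\hat v)\sum\mathsf C_{ij}\partial_i\partial_j\phi=0$ for test functions $\phi$. As $v-\hat v$ vanishes continuously on the boundary, a cutoff extends this to all $\phi\in W^{2,4}\cap W_0^{1,4}$. Solving $\sum\mathsf C_{ij}\partial_i\partial_j\phi=v-\hat v$ gives $v=\hat v$. Hence $v\in C^1$ and $\mathsf C\nabla v=\nabla^\perp\psi$ for some $\psi\in C^1$.

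By difference quotients, $\hh\in W^{2,2}_{loc}(\Lq)$, and its Hessian $\mathsf H$ satisfies $\tr(\sigma''\mathsf H)=0$. A traceless $2\times2$ matrix is minus its adjugate. Therefore
\[
\sigma''\mathsf H\nabla v=-\mathrm{adj}(\mathsf H)\,\mathsf C\nabla v=-\nabla^\perp[\psi(\nabla\hh)],
\]
which is divergence free.
\end{proof}

\begin{lem}\label{L_speeds}
Let $s_1\ge s_2\ge0$ and $p_i=(1-s_i)/2$. Then $v^{-\be_1}\le Cp_2$ and $v\ge cp_2^2/p_1$. Consequently, by symmetry, $\min_{\alpha}v^\alpha/(1+v)\to0$ as $s\to\partial\Sq$, and $\sup_\Sq v^\alpha/v=2$ for each $\alpha\ne0$.
\end{lem}
\begin{proof}
On a large torus of slope close to $s$, let $\hat h$ be $h$ minus its linear part and its mean. Apply $\E D^*g=0$ to $g(e)=\hat h(\text{top of }e)$. The height of the top before a move equals the height of the base after it, plus $\ell_e-3$. Also $\sum_i\E(\hat h(\be_i)-\hat h(0))^2\to2-|s|^2$. Passing to $\mu_s$, and writing $\bar r=\E\sum_{x_e=0}r_e$, we get
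\begin{equation}\label{eq_speed}
\E\sum_{x_e=0}(\ell_e-1)(1-s\cdot d_e)=2\bar r-2p_1(1-p_1)-2p_2(1-p_2).
\end{equation}
An edge in direction $i$ is decreasing with probability $p_i$. So $\bar r=\frac14\E|(\partial_1^2+\partial_2^2)h|\le p_1+p_2$, and the right side of \eqref{eq_speed} is at most $4p_2^2$. For $d_e\ne\be_1$ we have $1-s\cdot d_e\ge2p_2$. Local minima have density at most $p_1$. These facts give $v^{-\be_1}\le Cp_2$.

The left side of \eqref{eq_speed} is nonnegative, so $\bar r\ge p_2/2$. A local minimum that is the base of $k$ towers carries total length at least $k^2/8$. Jensen's inequality gives $v\ge c\bar r^2/p_1$.

It follows that $v^{-\be_1}/(1+v)\le C\sqrt{p_1}$. For the last claim, let $p_1\to0$ with $p_2$ fixed and use $v^\alpha+v^{-\alpha}=2v$.
\end{proof}

\section{Regularity in the liquid region}\label{S_regularity}

\begin{prop}\label{P_regular}
The measures $\P_n$ are regular on $\Lq$, with slope $\nabla\hh$. For each compact $K\subset\Lq$ and each $p$ there is $C$ such that $n^{-2}\sum_{x\in nK}e^{p\rho_x}\le C$, outside an event whose probability decays faster than any power of $n$.
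\end{prop}

Fix a compact convex set of slopes $K'=-K'\subset\Sq$ containing a neighborhood of $\nabla\hh(K)$. For a square $B$ of side $R$ put $\eta=R^{-1/20}$, and let $u_\eta$ be the average of $u$ over squares of side $\eta R$. We call $B$ \emph{good} if the following holds for $h$ and for $-h$. Let $B'\subset B$ be a square and $\varphi$ a quadratic polynomial, with $\nabla\varphi\in K'$ on $2B$ and $h\le\varphi$ on $\partial B'$. Then $w=(h-\varphi)_+\mathbf 1_{B'}$ satisfies
\begin{equation}\label{eq_good}
c\int|\nabla w_\eta|^2\le\int w\,\dv\sigma'(\nabla\varphi)+C\eta R^2 .
\end{equation}

\begin{lem}\label{L_good}
For suitable $c,C$ and large $R$, given any heights outside $B$, the square is good with probability at least $1-e^{-R^{3/2}}$.
\end{lem}
\begin{proof}
We need two counts for squares of side $r$.

(a) If $s\in(1-\eta)\overline\Sq$ and $1\le k\le\eta r$, then at most $\exp(-r^2\sigma(s)+Crk/\eta)$ height functions have boundary values within $k$ of a given plane of slope $s$. Indeed, one can place arbitrary such functions in a grid of squares, with gaps $Ck/\eta$, and interpolate.

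(b) If $s\in K'$, then boundary values within $O(1)$ of such a plane have at least $\exp(-r^2\sigma(s)-Cr^{5/3})$ extensions. Indeed, under $\mu_s$ the entropy of a square given its boundary is at least $-r^2\sigma(s)-Cr$. By (F1) that boundary is within $r^{2/3}$ of a plane, except with probability $e^{-cr^{1/3}}$. Choose the best such boundary and interpolate in a collar of width $Cr^{2/3}$.

Fix $B'$ and $\varphi$. Let $A'$ be the set of height functions on $B'$ that equal $\lfloor\varphi\rfloor$ on $\partial B'$ and on a grid of mesh $\sqrt R$. By (b), $\log|A'|\ge-\int_{B'}\sigma(\nabla\varphi)-C\eta R^2$.

Condition on the values of $h$ on $\partial B'$. Split the extensions into $e^{C\sqrt R}$ classes $A$ of sup-norm diameter $R^{3/4}$. The Ahlswede--Daykin inequality $|A||A'|\le|A\vee A'||A\wedge A'|$ \cite{AD} gives $\P(A)\le|A\vee A'|/|A'|$. The elements of $A\vee A'$, extended by $\lfloor\varphi\rfloor$, lie within $CR^{3/4}$ of $u=\varphi+w$, where $w$ is computed from any member of $A$.

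Apply (F3) repeatedly to even translates of $A\vee A'$ over a square of side $\eta R$, with a fraction $\eta$ of them replaced by a single flat function. This produces at least $|A\vee A'|e^{-C\eta R^2}$ height functions on $B'$ within $CR^{3/4}$ of $(1-\eta)u_\eta$. The second derivatives of $u_\eta$ are $O(1/(\eta R))$. So (a), with $r=R^{17/20}$ and $k=CR^{3/4}$, gives
\[
\log\P(A)\le\int_{B'}\bigl[\sigma(\nabla\varphi)-\sigma((1-\eta)\nabla u_\eta)\bigr]+C\eta R^2 .
\]
By Proposition \ref{P_sigma}, $\sigma(s')\ge\sigma(s)+\sigma'(s)\cdot(s'-s)+c|s'-s|^2$ for $s\in K'$ and $s'\in\overline\Sq$. Hence a class in which \eqref{eq_good} fails has probability at most $e^{-\eta R^2}$. Sum over the classes, over $B'$, and over a polynomially large net of $\varphi$.
\end{proof}

\begin{lem}\label{L_flat}
There are $\vartheta\in2^{-\mathbb N}$ and $\eps_0,C>0$ with the following property. Let $B$ be good, let $R^{-1/200}\le\eps\le\eps_0$, and let $h$ be within $\eps R$ on $B$ of a plane whose slope is near $\nabla\hh(K)$. Then on $\vartheta B$ it is within $\frac12\eps\vartheta R$ of a plane whose slope differs by at most $C\eps$.
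\end{lem}
\begin{proof}
Consider a sequence with $\eps\to0$ and slopes tending to $s$. Subtract the plane, divide by $\eps R$, and rescale $B$ to unit size. We get functions $u$ with $|u|\le1$ and Lipschitz constant $C/\eps$. Mollification changes them by $O(\eta/\eps)=o(1)$. For a quadratic $q\ge u$ on the boundary of a subsquare, \eqref{eq_good} becomes
\[
c\int|\nabla((u-q)_+)_\eta|^2\le\int(u-q)_+\bigl(\tr(\sigma''(s)q'')+o(1)|q''|\bigr)+C\eta\eps^{-2}.
\]
For constant $q$ this gives $(u-q)_+\le C\eta^{1/4}/\eps=o(1)$. So $\pm u$ obey the maximum principle on squares, up to $o(1)$. For a paraboloid $q$ it bounds the Dirichlet energy of $u_\eta$ on the middle half of the square.

By the Courant--Lebesgue lemma, a subsequence converges locally uniformly there. The displayed inequality shows that the limit is a viscosity solution of $\tr(\sigma''(s)u'')=0$. The claim follows from interior estimates for this equation.
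\end{proof}

\begin{proof}[Proof of Proposition \ref{P_regular}]
Choose $\delta$ small. By (F2), outside an event of probability $e^{-cn^2}$, for every $x\in nK$ the function $h$ is within $\eps_0R$ of a plane of slope $\nabla\hh(x/n)$ on the square of dyadic side $R\approx\delta n$ centered at $x$. Iterate Lemma \ref{L_flat} with $\eps_{k+1}=\max(\eps_k/2,R_{k+1}^{-1/200})$. The iteration continues until it meets a bad square or reaches a fixed scale. The slopes stay near $\nabla\hh(x/n)$, so $\rho_x$ is at most a constant times the last scale reached. Thus
\[
e^{p\rho_x}\le C+\sum_{R\le\delta n\text{ dyadic}}e^{CpR}\,\mathbf 1\{\text{the square of side $R$ centered at $x$ is bad}\}.
\]
Lemma \ref{L_good} bounds the expectation of the right side. It also excludes bad squares with $R>(\log n)^{3/4}$, outside an event of superpolynomially small probability. For each smaller $R$, split the squares into $O(R^2)$ families of disjoint squares. In each family the bad events are dominated by independent ones. By Hoeffding's inequality their frequency is at most $e^{-R^{3/2}}+n^{-1/2}$, again outside such an event. This proves the second claim.

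Finally, take a local limit of the law seen from $x$, averaged over a box whose macroscopic size tends to zero slowly around a point $z$. It is a translation-invariant Gibbs measure. As $\eps_0$ is arbitrary, the iteration shows that its asymptotic slope is almost surely $\nabla\hh(z)$. By (F2) it equals $\mu_{\nabla\hh(z)}$.
\end{proof}

\section{Proofs of Theorems \ref{T_ASM} and \ref{T_general}}\label{S_proofs}

We assume the hypothesis of Theorem \ref{T_general}. Let $O$ be the union of the finitely many components of $\Lq$ that meet the support of $f$. We regard $\A$, $v$ and $v^\alpha$ as functions on $O$, and put $\cE(\gamma)=\int_O\nabla\gamma\cdot\A\nabla\gamma$.

\subsection{The boundary condition}

Since $\tr(\sigma''\mathsf H)=0$, the map $\nabla\hh$ is locally quasiregular after a reflection. So on each component it is open or constant. It is proper by hypothesis, hence it maps each component onto $\Sq$.

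By Proposition \ref{P_sigma}, $\dv(\A\nabla(1/v))=0$, and
\[
\cE(\varphi)=\int\nabla(v\varphi)\cdot\sigma''\nabla(v\varphi),\qquad\varphi\in C_c^\infty(O).
\]
By Lemma \ref{L_speeds} the positive solution $1/v$ is not constant on any component. Therefore $\cE$ is transient, and the completion $\mathcal H_0$ of $C_c^\infty(O)$ in $\cE$ embeds in $H^1_{loc}$. Let $\varphi_f\in\mathcal H_0$ represent the functional $\gamma\mapsto\int fv\gamma$. Then $\cE(\varphi_f)=\mathsf G(f)<\infty$.

Let $P$ consist of one small square in each component of $O$, and pin the heights $h_P$ on $nP$.

\begin{prop}\label{P_boundary}
If $\Q(g_n)$ is bounded, then every limit $\gamma$ in Proposition \ref{P_hom} belongs to $\mathcal H_0$.
\end{prop}
\begin{proof}
{\bf Step 1: barriers.} For $\alpha\ne0$ put $\theta^\alpha=\cA^{-1}DD^*\omega^\alpha$. By Lemma \ref{L_flows},
\[
\cA\theta^\alpha\ge0,\qquad\theta^\alpha\ge0,\qquad\theta^\alpha+\theta^{-\alpha}=2 .
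\]
Caccioppoli's inequality bounds the energy of $\theta^\alpha$ on compact subsets of $O\setminus P$. The paths of Lemma \ref{L_paths} are local, so claim 3 of Proposition \ref{P_hom} applies there. For every test function $f'$ we have $\langle\theta^\alpha,DX_{f'}\rangle=\langle\omega^\alpha,DX_{f'}\rangle\to\int f'v^\alpha$. Hence $\E\tilde\theta^\alpha\to v^\alpha/v$ on $O\setminus P$.

{\bf Step 2: the barriers are positive.} Test $\cA(\theta^\alpha+\eps)\ge0$ against $\zeta^2/(\theta^\alpha+\eps)$, where $\zeta$ is a smooth cutoff. This bounds the energy of $\log(\theta^\alpha+\eps)$ on compact subsets of $O\setminus P$, uniformly in $\eps$.

Fix $\delta>0$. Since $\nabla\hh$ is onto $\Sq$, Lemma \ref{L_speeds} gives a ball $B$ in each component, outside $P$, on which $v^\alpha/v>2-\delta$. For $y$ uniform in $nB$, we have $\tilde\theta^\alpha(y)\ge1$ with probability at least $1-\delta-o(1)$. Let $x$ be uniform in $nK$, where $K$ is a compact set of positive area in the same component, disjoint from $P$. Lemma \ref{L_paths} and Poincar\'e's inequality give
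\[
\limsup_n\E\bigl|\log(\tilde\theta^\alpha(x)+\eps)-\log(\tilde\theta^\alpha(y)+\eps)\bigr|\le C,
\]
with $C$ independent of $\eps$. Thus $\lim_{\eps\to0}\limsup_n\P(\tilde\theta^\alpha(x)<\eps)=0$.

{\bf Step 3: truncation.} Passing to positive and negative parts, we may assume $g_n\ge0$. The function $\theta=\min_\alpha\theta^\alpha$ satisfies $\cA\theta\ge0$. So $u=(g_n-M\theta)_+$ obeys $\Q(u)\le\Q(g_n-M\theta,u)\le\Q(g_n,u)$. It follows that $\Q(g_n\wedge M\theta)\le4\Q(g_n)$.

Let $\gamma_M$ be the limit associated with $g_n\wedge M\theta$. The energies $\cE(\gamma_M)$ are bounded uniformly in $M$, and
\[
0\le\gamma_M\le M\min_\alpha v^\alpha/v .
\]
By Step 2 and the $L^{3/2}$ bound on $\tilde g_n$, we have $\gamma_M\to\gamma$ in $L^1_{loc}$. It therefore suffices to show $\gamma_M\in\mathcal H_0$.

Exhaust $O$ by smooth sets $O_j$. Let $u_j$ solve $\dv(\A\nabla u_j)=0$ in $O_j$ with the boundary values of $\gamma_M$. By Lemma \ref{L_speeds} and the hypothesis, $\gamma_M\le\eps_j(1+1/v)$ on $\partial O_j$ with $\eps_j\to0$. The function $1+1/v$ is a solution, so $0\le u_j\le\eps_j(1+1/v)$ in $O_j$. The functions $(\gamma_M-u_j)\mathbf 1_{O_j}$ lie in $\mathcal H_0$, have energy at most $\cE(\gamma_M)$, and converge locally to $\gamma_M$. Hence $\gamma_M\in\mathcal H_0$.
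\end{proof}

\begin{prop}\label{P_CLT}
Let the squares of $P$ have side $\delta$, with centers in a fixed compact subset of $O$ that may depend on $n$. Put $Y=X_f-\E[X_f\mid h_P]$. Then $\limsup_n\E Y^2\le\mathsf G(f)$. Moreover, $Y$ converges in law to $\mathcal N(0,\mathsf G(f))$ as $n\to\infty$ and then $\delta\to0$.
\end{prop}
\begin{proof}
Pass to a subsequence along which the centers converge. For the kernel $g$ of $X_f$ we have $\E Y^2=\Q(g)=\langle g,DX_f\rangle\le C_\delta\Q(g)^{1/2}$. So these quantities are bounded. By Propositions \ref{P_hom} and \ref{P_boundary}, any limit $w$ of $\E Y^2$ satisfies $w=\cE(\gamma,\varphi_f)\le\sqrt{w\,\mathsf G(f)}$. This is the first claim.

Now let $g$ be the kernel of $G=e^{itY}$, treating real and imaginary parts separately. Its energy is at most $1$. Let $\gamma\in\mathcal H_0$ be its limit. On short moves $DG=itG\,DX_f+o(n^{-2})$, and long moves are negligible. So the identity $\Q(g,\varphi_n)=\langle DG,\varphi_n\rangle$ gives
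\[
\cE(\gamma,\varphi)=it\,\lim\E G\cdot\cE(\varphi_f,\varphi),\qquad\varphi\in C_c^\infty(O\setminus P).
\]
Also $\E[GY]=\langle g,DX_f\rangle\to\cE(\gamma,\varphi_f)$. Points have zero capacity, so the distance from $\varphi_f$ to $C_c^\infty(O\setminus P)$ tends to $0$ with $\delta$. Hence
\[
\E[Ye^{itY}]-it\,\mathsf G(f)\,\E e^{itY}\to0
\]
in the double limit. Since $Y$ is bounded in $L^2$, this identifies the limiting characteristic function.
\end{proof}

\subsection{Removing the conditioning}

Fix a disc $U$ with closure in $\Lq$. Inside it, fix discs $B_1,B_2$ with disjoint closures and a disc $B_0$ with closure in $B_2$. Let $X_1$ be a statistic $X_{f_1}$, where $f_1\in C_c^\infty(U)$ is nonnegative and at least $1$ on $B_1$.

\begin{lem}\label{L_info}
For every $\eps>0$ and all sufficiently small $\delta$ the following holds. Let $\F$ be obtained by revealing heights outside $nU$, possibly up to a stopping time. Let $G$ be increasing on each atom of $\F$, with $|G|\le1$, and put $W=\E\Cov(G,X_1\mid\F)$. Let $P$ be a square of side $\delta$. Then, on average over the center of $P$ in $B_0$,
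\[
\E\bigl|\E[G\mid\F,h_P]-\E[G\mid\F]\bigr|\le\eps(1+W)+o(1).
\]
\end{lem}
\begin{proof}
Let $g$ be the kernel of $G$, with the data of $\F$ pinned. By Corollary \ref{C_HS}, $g\ge0$, $\Q(g)\le1$ and $g\le n^C$. The polynomial bound lets us discard, in every estimate below, the exceptional event of Proposition \ref{P_regular}. Outside that event, spatial averages of $e^{p\rho_x}$ over $nU$ are bounded. In particular $nB_1$ contains at least $cn^2$ local minima, because every site $x$ has one within distance $2\rho_x$.

Choose a smooth $\chi$ that equals $1$ near $P$, is supported in $B_2$, and has $\|\chi\|_{H^1}\le\eps$. This is possible for small $\delta$. We translate $\chi$ with $P$ and evaluate it at $x_e/n$. If $\Phi$ is a function of $(\F,h_P)$ with $|\Phi|\le1$, then $\langle g,D\Phi\rangle=\langle\chi g,D\Phi\rangle+o(1)$. So it suffices to bound $\E|D^*(\chi g)|$. On average over the center of $P$,
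\begin{equation}\label{eq_chi}
\chi(x/n)^2\le C\eps^2,\qquad|\chi(x/n)-\chi(y/n)|^2\le C\eps^2|x-y|^2/n^2 .
\end{equation}

Let $m(h)$ be one plus the average of $g$ over the singletons in $nB_1$. Since $g\ge0$ and $W=\langle g,DX_1\rangle$, we have $\E m\le C(1+W)$. The passive edges and Jensen's inequality give
\begin{equation}\label{eq_m}
\E\sum_{\tau\subset nB_2}c_\tau\bigl(m(h+\tau)-m(h)\bigr)^2\le Cn^{-2}.
\end{equation}
Since $m\ge1$, the same bound holds for $\sqrt m$.

Let $S(h)^2$ be the sum under the expectation in \eqref{eq_paths}. For each nonexceptional $h$, the macroscopic gradient of $\tilde g$ has $L^{3/2}(U)$ norm at most $CS$. By Sobolev's inequality, $\tilde g$ is within $CS$ of a constant in $L^6(U)$. Hence, for each fixed $p$,
\begin{equation}\label{eq_gm}
n^{-2}\,\E\sum_{e\subset nB_2}\max_{x\in e}\rho_x^p\,(g(e)-m)^2\le C .
\end{equation}

Let $\Q'$ be the form of Proposition \ref{P_Bochner} with everything outside $nB_2$ pinned. The product rule and \eqref{eq_chi}--\eqref{eq_gm} give, on average over $P$,
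\[
\Q'(\chi(g-m))\le C\eps^2,\qquad\Q'(\chi\sqrt m)\le C\eps^2(1+W).
\]
These bound the second moments of $D^*(\chi(g-m))$ and $D^*(\chi\sqrt m)$. For $a=m$ or $a=\sqrt m$, Cauchy--Schwarz and \eqref{eq_m} give $\E|D^*(\chi a)-aD^*\chi|^2\le C\eps^2$. Therefore
\[
\E|D^*(\chi g)|\le C\eps+(\E m)^{1/2}\bigl(\E\,m(D^*\chi)^2\bigr)^{1/2}\le C\eps(1+W).\qedhere
\]
\end{proof}

The lemma is useful only if $W$ is bounded. We obtain this by a continuity argument.

\begin{lem}\label{L_tight}
For every $f\in C_c^\infty(\Lq)$, $\sup_n\Var X_f<\infty$.
\end{lem}
\begin{proof}
Covariances of heights are nonnegative by Corollary \ref{C_HS}. Covering the support of $f$ by discs $B_1$, we see that it suffices to treat $X=X_1$. By Proposition \ref{P_CLT} there is $C_1$ such that, for every square $P$ of fixed size in the same component and all large $n$,
\begin{equation}\label{eq_C1}
\E\Var(X\mid h_P)\le C_1 .
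\end{equation}
Reveal the sites outside $nU$ one at a time, each adjacent to a known site. Let $\Sigma_j^2=\Var(X\mid\F_j)$. By (F1), $|\Sigma_{j+1}-\Sigma_j|\le C_2$. At the last step $\E\Sigma^2\le C_1$, by \eqref{eq_C1} for a square outside $U$.

Let $M$ be a large constant, and suppose $\Sigma_0>M$ for arbitrarily large $n$. Stop when $\Sigma_j\le M$ for the first time, or at the last step, and call the resulting $\sigma$-field $\F$. With probability at least $1-C_1/M^2$ the stopped value lies in $[M-C_2,M]$, and its mean is at most $2M$.

Let $G$ be $(X-\E[X\mid\F])/M$ truncated to $[-1,1]$. Then $W\le2M$. Lemma \ref{L_tails}, applied on each atom, gives $\E|G-\E[G\mid\F]|\ge c$, where $c>0$ does not depend on $M$.

On the other hand, Lemma \ref{L_info} with $\eps=M^{-2}$ gives a square $P$ for which
\[
\E\bigl|\E[G\mid\F,h_P]-\E[G\mid\F]\bigr|\le3/M .
\]
By \eqref{eq_C1}, $\E|G-\E[G\mid\F,h_P]|\le\sqrt{C_1}/M$. For large $M$ these three bounds contradict each other.
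\end{proof}

\begin{proof}[Proof of Theorem \ref{T_general}]
By Lemmas \ref{L_tight} and \ref{L_tails}, the centered statistics have uniform exponential tails. So it suffices to prove convergence in law.

Write $f=f_+-f_-$ with nonnegative $f_\pm\in C_c^\infty(O)$. Apply Lemma \ref{L_info} to truncations of $X_{f_\pm}-\E X_{f_\pm}$, revealing one square in each component in turn. Here $W$ is bounded, by Lemma \ref{L_tight}. Removing the truncation, we find centers for which
\[
\lim_{\delta\to0}\limsup_{n\to\infty}\E\bigl|\E[X_f\mid h_P]-\E X_f\bigr|=0 .
\]
Together with Proposition \ref{P_CLT}, this gives \eqref{eq_main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T_ASM}]
We verify the hypothesis of Theorem \ref{T_general}. By Proposition \ref{P_sigma}, (F4) applies. It gives the required behavior at the points of $\partial\Lq$ inside the open square.

Near a point of the boundary of the square, including a corner, the boundary values agree with an affine function of slope $(\pm1,\pm1)$. Extend $\hh$ outside the square by this function. The extension has extremal slope along the lines containing the sides. So, in a small box around the point, every competitor agrees with it on these lines, and it is a minimizer in that box. Its gradient lies in $\partial\Sq$ outside the square. By (F4), $\nabla\hh$ approaches $\partial\Sq$ at the point.
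\end{proof}

\end{document}
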